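\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true,allcolors=blue}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\X}{\mathbf X}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Gaussian rough paths in the Besov scale: the exact threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Gaussian process with stationary increments and at least two independent, identically distributed components is shown to have a canonical rough path lift if and only if its variance function has a locally square integrable derivative. If this condition fails, mollified differential equations diverge for every system of vector fields with a non-zero bracket at the initial point. If it holds, the Besov regularity of the lift is determined exactly for all finite integrability parameters, and the Jacobian of the solution flow has moments of all orders, with no hypothesis on the Cameron--Martin space. The construction does not need stationarity and covers, for instance, every Lipschitz covariance. The main tool is an elementary integration scheme for Wick's formula, which removes the mixed derivative of the covariance from all moments of all iterated integrals.
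\end{abstract}

\tableofcontents

\section{Introduction}

Consider the differential equation
\begin{equation}\label{E:main}
 dY_t=\sum_{i=1}^n f_i(Y_t)\,dX^i_t,\qquad Y_0=y,
\end{equation}
with smooth vector fields and a continuous Gaussian signal $X$. To give it a meaning, one replaces $X$ by a mollification $X^\eps$ and asks whether the classical solutions $Y^\eps$ converge. By the theory of Lyons \cite{L}, they do if sufficiently many iterated integrals of $X^\eps$ converge in a suitable metric. Their limit $\X$ is the \emph{canonical lift} of $X$. The basic question on Gaussian rough paths is to decide, from the covariance, whether this limit exists.

Coutin and Qian \cite{CQ} showed that fractional Brownian motion has a canonical lift for Hurst parameter $H>1/4$, and that the approximating L\'evy areas diverge for $H\le1/4$. Friz and Victoir \cite{FV1} constructed the lift of any process with independent components whose covariance has finite two-dimensional $\rho$-variation for some $\rho<2$. Conditions under which this hypothesis can be verified are given in \cite{FGGR}, and a construction based on the regularity of Cameron--Martin paths is given in \cite{GK}. These conditions are sufficient, and they are sharp in the sense that they stop at $H=1/4$. To our knowledge, no necessary and sufficient condition was known, even for stationary increments. For the continuity of $X$ itself, that case is settled by the Dudley--Fernique theorem \cite{F}.

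We give such a condition, together with the regularity and integrability of the resulting objects (see Theorems \ref{T:equiv}, \ref{T:Besov} and \ref{T:tail}, and Corollary \ref{C:Jacobian}). Below, $\mathbf B^\alpha_{p,q}$ denotes the Besov rough path space of Friz and Seeger \cite{FS}.

\begin{theorem}\label{T:intro}
Let $X$ be a continuous centred Gaussian process with stationary increments and $n\ge2$ independent, identically distributed components. Set $V(u)=\frac12\EE|X^1_u-X^1_0|^2$.
\begin{enumerate}[(a)]
\item If $V\in H^1_\loc(\RR)$, then $X$ has a canonical lift $\X$. For all $f\in C^\infty_b$, the solutions $Y^\eps$ converge, and the Jacobian of the limiting flow has moments of all orders. For $0<\alpha<1$, $1/\alpha<p<\infty$ and $0<q<\infty$, the lift, taken at any level $N\ge2$, belongs almost surely to $\mathbf B^\alpha_{p,q}$ if and only if
\[
 \int_0^1\Big(h^{1-4\alpha}\int_0^h V'(u)^2\,du\Big)^{q/4}\frac{dh}h<\infty .
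\]
\item If $V\notin H^1_\loc(\RR)$, $f\in C_b^\infty$, and $[f_i,f_j](y)\ne0$ for some $i,j$, then no sequence $Y^{\eps_k}$ with $\eps_k\to0$ converges in law in the space of continuous paths.
\end{enumerate}
\end{theorem}

In terms of the spectral measure $\nu$ of the noise $\dot X^1$, the condition reads
\begin{equation}\label{E:criterion}
 \sum_{k\ge1}\frac{\nu([k,k+1))^2}{k^2}<\infty .
\end{equation}
For a random Fourier series $\sum_k a_k(\xi_k\cos kt+\xi_k'\sin kt)$ with independent standard Gaussian variables $\xi_k,\xi_k'$, it is $\sum_k k^2a_k^4<\infty$. No monotonicity or convexity of the coefficients is involved.

Among power laws the threshold is, necessarily, the familiar one. The processes that are new here have covariances of infinite $\rho$-variation for every $\rho<2$. Some of them require a lift to level four, and some are almost as regular as Brownian motion (see Remarks \ref{R:log} and \ref{R:lacunary}).

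\subsection{Integrating out Wick pairings}

For a smooth Gaussian process with covariance $R$, a moment of iterated integrals is a sum, over pairings of $2m$ time variables, of integrals of the form
\begin{equation}\label{E:Wick}
 \int\prod_{\text{pairs }\{a,b\}}\partial_1\partial_2R(t_a,t_b)\,dt
\end{equation}
over a product of simplices. For rough processes $\partial_1\partial_2R$ is only a distribution. One would like to integrate one variable of each pair, but each integration places a neighbouring variable inside a new factor, after which that neighbour can no longer be integrated explicitly. A fixed choice of variables therefore does not work in general.

Our observation is that an adaptive choice always works: whenever a variable has just been used as a limit of integration, integrate its \emph{partner} next. This turns \eqref{E:Wick} into $2^m$ integrals containing only first derivatives of $R$ (Lemma \ref{L:reduce}). In each of them every remaining variable carries exactly one derivative, so that the Cauchy--Schwarz inequality applies (Lemma \ref{L:CS}). With $\sigma_i^2(u,v)=\EE|X^i_v-X^i_u|^2$ and
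\begin{equation}\label{E:rho}
 \varrho(s,t)^4:=(t-s)\max_i\sup_{v\in[s,t]}\int_s^t|\partial_1\sigma_i^2(u,v)|^2\,du,
\end{equation}
the outcome is the bound
\begin{equation}\label{E:moment}
 \big|\EE\big[\X^{w_1}_{st}\cdots\X^{w_\ell}_{st}\big]\big|\le(2m-1)!!\,\varrho(s,t)^{2m},
 \qquad |w_1|+\dots+|w_\ell|=2m,
\end{equation}
for iterated integrals indexed by arbitrary words. Stationarity plays no role in it (Theorem \ref{T:lift}). In the setting of Theorem \ref{T:intro}, $\varrho(s,t)^4$ is comparable to the variance of $\int_s^t(X^1_u-X^1_s)\,dX^2_u$. This single integral therefore controls all the others, with constants that do not depend on the covariance.

Wick expansions of iterated integrals were used by Baudoin and Coutin \cite{BC}. The closest earlier work is that of Cass and Ferrucci \cite{CF}, who compute the expected signature of fractional-type processes with $H>1/4$. They integrate out pairs of adjacent variables, and treat the other pairs by pointwise bounds on $\partial_1\partial_2R$. Integrals of level four are estimated in \cite{FR} for $\rho<2$, and in \cite{H} for mollified and rescaled fractional Brownian motion with $H\le1/4$.

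\subsection{Besov regularity and integrability}

Friz and Seeger \cite{FS} built the deterministic theory of Besov rough paths, and proved that fractional Brownian motion with $1/4<H\le1/2$ lifts to $\mathbf B^H_{p,\infty}$ for finite $p$. They also proposed a general Gaussian theory in this scale. Theorem \ref{T:lift} provides one, and Theorem \ref{T:Besov} shows that it is optimal for stationary increments. Their results on differential equations \cite[Section 5]{FS} then transfer the regularity to solutions of \eqref{E:main}.

Integrability of the Jacobian is the starting point of Malliavin calculus for \eqref{E:main}. It was obtained by Cass, Litterer and Lyons \cite{CLL}, who introduced the count of intervals used in Section \ref{S:tail} and estimated it by Gaussian isoperimetry. Their argument needs Cameron--Martin paths to be regular enough for Young integration against $X$. This holds when $\rho<3/2$, or under the additional hypotheses of \cite{FGGR}, but it does not follow from \eqref{E:criterion}. We replace isoperimetry by a version of \eqref{E:moment} for many intervals at once.

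We point out the limits of these results. Necessity is proved only for stationary increments and identically distributed components. Without stationarity, the hypothesis of Theorem \ref{T:lift} and that of \cite{FV1} are not comparable. We work with mollifications and do not prove convergence of piecewise linear approximations. Finally, for fractional Brownian motion itself, the tail bounds of \cite{CLL} are stronger than ours; see also \cite{BGW}.

\subsection{Notation}

Equations are solved on $[0,1]$, while $X$ is indexed by $\RR$. We write $X_{st}=X_t-X_s$. A \emph{mollifier} is a function $\varphi\in C_c^\infty(-1,1)$ with integral one, and
\[
 X^\eps_t=\int X_{t-\eps u}\,\varphi(u)\,du,\qquad0<\eps\le1.
\]
For a word $w=w_1\cdots w_k$ in the letters $1,\dots,n$, of length $|w|=k$, we set
\[
 \X^{\eps,w}_{st}=\int_{s<t_1<\dots<t_k<t}\dot X^{\eps,w_1}_{t_1}\cdots\dot X^{\eps,w_k}_{t_k}\,dt_1\cdots dt_k .
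\]
The homogeneous norm at level $N$ is $\|\X_{st}\|_N=\max_{1\le|w|\le N}|\X^w_{st}|^{1/|w|}$. It is equivalent to the Carnot--Carath\'eodory norm. We omit $N$ when $N=4$, and write $\X_I=\X_{st}$ for $I=[s,t]$. The class $C_b^\infty$ consists of smooth functions that are bounded together with all derivatives.

\section{Covariances of Sobolev type}

\subsection{Variograms}

In this subsection and the next, $X$ is a real-valued, continuous, centred Gaussian process. Its variogram is $\sigma^2(s,t)=\EE X_{st}^2$.

\begin{definition}\label{D:Sobolev}
The process $X$ has a \emph{Sobolev variogram} if there is $K<\infty$ such that the functions
\[
 s\mapsto\sigma^2(s,t),\quad t\in[-1,2],\qquad\text{and}\qquad s\mapsto\sigma^2(s,s+u),\quad|u|\le2,
\]
are absolutely continuous on $[-1,2]$, with derivatives of norm at most $K$ in $L^2(-1,2)$. We then set $G=-\frac12\partial_1\sigma^2$, in a jointly measurable version.
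\end{definition}

\begin{remark}
Every process with a Lipschitz covariance has a Sobolev variogram, and so does fractional Brownian motion with $H>1/4$. A process given on $[0,1]$ may be extended by constants. It then suffices to check the two bounds on $[0,1]^2$.
\end{remark}

Let $X^\eps$ and $X^{\eps'}$ be obtained from two mollifiers $\varphi$ and $\varphi'$, and define
\[
 G^{\eps\eps'}(s,t)=\iint G(s-\eps u,t-\eps'v)\,\varphi(u)\varphi'(v)\,du\,dv,\qquad s,t\in[0,1].
\]
The kernel $G^{\eps\eps}$ is formed with $\varphi$ in both variables. The kernels $G^{\eps'\eps}$ and $G^{\eps'\eps'}$ are defined in the same manner.

\begin{lemma}\label{L:mollify}
Assume that $X$ has a Sobolev variogram. Then $G^{\eps\eps'}$ is smooth, $\partial_2G^{\eps\eps'}(s,t)=\EE\dot X^\eps_s\dot X^{\eps'}_t$, and
\begin{equation}\label{E:mollbound}
 \sup_t\|G^{\eps\eps'}(\cdot,t)\|_{L^2(0,1)}+\|s\mapsto G^{\eps\eps}(s,s)\|_{L^2(0,1)}\lesssim_{\varphi,\varphi'}K.
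\end{equation}
As $\eps,\eps'\to0$, we have $G^{\eps\eps'}\to G$ in $L^2([0,1]^2)$. Moreover, weakly in $L^2(0,1)$, we have $G^{\eps\eps'}(\cdot,t)\to G(\cdot,t)$ for every $t$, and $s\mapsto G^{\eps\eps}(s,s)$ tends to zero.
\end{lemma}

\begin{proof}
Let $\Sigma^{\eps\eps'}$ be the corresponding mollification of $-\frac12\sigma^2$, so that $G^{\eps\eps'}=\partial_1\Sigma^{\eps\eps'}$. It differs from $\EE X^\eps_sX^{\eps'}_t$ by the sum of a function of $s$ and a function of $t$. This gives the formula for $\partial_2G^{\eps\eps'}$. Since $\Sigma^{\eps\eps}$ is symmetric,
\[
 G^{\eps\eps}(s,s)=\frac12\frac d{ds}\Sigma^{\eps\eps}(s,s)=-\frac14\iint\frac d{ds}\sigma^2(s-\eps u,s-\eps v)\,\varphi(u)\varphi(v)\,du\,dv.
\]
Both bounds in \eqref{E:mollbound} now follow from Minkowski's inequality. The strong convergence holds because $G\in L^2([-1,2]^2)$. Finally, $\Sigma^{\eps\eps'}\to-\frac12\sigma^2$ uniformly, and $\sigma^2$ vanishes on the diagonal. Together with \eqref{E:mollbound}, this yields the two weak limits.
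\end{proof}

\subsection{Stationary increments}

If $X$ has stationary increments, then $\sigma^2(s,t)=2V(t-s)$, where
\[
 V(u)=\int_\RR\frac{1-\cos\xi u}{\xi^2}\,\nu(d\xi)
\]
for a symmetric measure $\nu$ with $\int(1+\xi^2)^{-1}\nu(d\xi)<\infty$. The integrand is read as $u^2/2$ at $\xi=0$. Thus $X$ has a Sobolev variogram if $V\in H^1_\loc$. For $h>0$, put
\begin{align*}
 r(h)^4&=h\int_0^hV'(u)^2\,du,\\
 S(h)&=h^4\sum_{k\in\ZZ}\frac{\nu\big(h^{-1}[k-\frac12,k+\frac12)\big)^2}{1+k^2},\\
 \mathcal A(h)&=\iint|\Phi_h(\xi,\zeta)|^2\,\nu(d\xi)\nu(d\zeta),\qquad\text{where}\quad
 \Phi_h(\xi,\zeta)=\int_{0<s<t<h}e^{i(\xi s+\zeta t)}\,ds\,dt.
\end{align*}
We set $r(h)=\infty$ if $V\notin H^1(0,h)$. Each cell of one of the grids above is covered by boundedly many cells of any other, with comparable indices. Hence, for every $h$, the finiteness of $S(h)$ is equivalent to \eqref{E:criterion}.

\begin{lemma}\label{L:spectral}
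With absolute constants, $r(h)^4\lesssim S(h)\lesssim\mathcal A(h)$.
\end{lemma}

\begin{proof}
Replacing $X_t$ by $X_{ht}$, we may assume that $h=1$.

{\it Step 1: the first inequality.} Suppose first that $\nu$ has compact support. Then $V'(u)=\int\xi^{-1}\sin(\xi u)\,\nu(d\xi)$. On $[0,1]$, the frequencies $|\xi|\le1/2$ contribute at most $\nu([-\frac12,\frac12])\lesssim S(1)^{1/2}$. The others contribute the imaginary part of
\[
 F(u)=\int_{|\xi|>1/2}\xi^{-1}e^{i\xi u}\,\nu(d\xi).
\]
Let $\chi$ be a multiple of the Fej\'er kernel such that $\chi\ge\mathbf 1_{[0,1]}$ and $\hat\chi$ is supported in $[-1,1]$. Then
\[
 \int_0^1|F|^2\le\int\chi|F|^2\lesssim\iint_{|\xi-\zeta|\le1,\ |\xi|,|\zeta|>1/2}\frac{\nu(d\xi)\nu(d\zeta)}{|\xi\zeta|}\lesssim S(1).
\]
For general $\nu$, apply this to the restrictions of $\nu$ to $[-L,L]$. The corresponding functions $V$ converge uniformly as $L\to\infty$, and the bound passes to the limit.

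{\it Step 2: the second inequality.} We have
\[
 \Phi_1(\xi,-\xi)=\int_0^1(1-u)e^{-i\xi u}\,du=\frac{1-\cos\xi}{\xi^2}-i\,\frac{\xi-\sin\xi}{\xi^2},
\]
so that $|\Phi_1(\xi,-\xi)|\gtrsim(1+|\xi|)^{-1}$. Performing the $s$-integral first shows that $|\partial_\zeta\Phi_1(\xi,\zeta)|\lesssim(1+|\xi|)^{-1}$. There is therefore $c>0$ such that $|\Phi_1(\xi,\zeta)|\gtrsim(1+|\xi|)^{-1}$ whenever $|\xi+\zeta|\le c$. Since $\nu$ is symmetric,
\[
 \mathcal A(1)\gtrsim\iint_{|\xi-\zeta|\le c}\frac{\nu(d\xi)\nu(d\zeta)}{1+\xi^2}.
\]
Divide each cell $[k-\frac12,k+\frac12)$ into $\lceil1/c\rceil$ equal parts. By the Cauchy--Schwarz inequality, the right-hand side is $\gtrsim S(1)$.
\end{proof}

\subsection{Facts on rough paths}

We use the following standard results. The first two are found in \cite[Appendix A and Chapters 10, 11]{FV2}.

\begin{enumerate}[(R1)]
\item Let $\X$ be a continuous random path in the free step-$N$ nilpotent group, with $\EE\|\X_{st}\|_N^m\le C_m|t-s|^{m/4}$ for all $m$. Then, for $\alpha<1/4$, all moments of its homogeneous $\alpha$-H\"older norm are bounded in terms of $\alpha$, $n$, $N$ and the $C_m$.

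\item Let $\alpha\in(1/5,1/4)$ and $f\in C^\infty_b$. The solution of \eqref{E:main} depends continuously on the geometric $\alpha$-H\"older rough path $\X$ of level four, and
\[
 \Big|Y_{st}-\sum_{1\le|w|\le4}f_w(Y_s)\X^w_{st}\Big|\lesssim_{f,\alpha}\|\X\|^5_{1/\alpha\text{-var};[s,t]}.
\]
Here $f_w=f_{w_1}\cdots f_{w_k}\mathrm{Id}$, the vector fields acting as derivations. On an interval where $\|\X\|_{1/\alpha\text{-var}}\le1$, the Jacobian of the flow and its inverse are bounded by a constant depending only on $f$ and $\alpha$. The same holds for the fundamental solution of a linear equation.

\item By \cite[Lemma 2.2 and Remark 5.3]{FS}, a continuous path in the step-$N$ group has finite $\mathbf B^\alpha_{p,q}$ norm, with $q<\infty$, if and only if
\[
 \sum_{j\ge1}2^{j\alpha q}\Big(\int_0^{1-2^{-j}}\|\X_{t,t+2^{-j}}\|_N^p\,dt\Big)^{q/p}<\infty .
\]
\end{enumerate}

\section{The pairing lemma}

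This section is deterministic. The first lemma rewrites an integral of the form \eqref{E:Wick}, and the second estimates the resulting terms.

\subsection{The statements}

A \emph{row} consists of a compact interval and a finite ordered set of \emph{points}. Fix finitely many rows, with $2m$ points in total. Their intervals may overlap or coincide. Let $I_a$ be the interval of the row containing the point $a$. For a set $A$ of points, define
\[
 \Delta(A)=\Big\{(t_a)_{a\in A}\in\prod_{a\in A}I_a:\ t_a<t_b\text{ whenever $a$ precedes $b$ in the same row}\Big\}.
\]
We write $\Delta$ when $A$ is the set of all points. Fix also a pairing of the points, and let $\bar a$ be the partner of $a$.

\begin{definition}
An \emph{arrow system} $(A,\pi)$ consists of a set $A$ containing exactly one point of each pair, and a map $\pi$ on $A$. For each $a\in A$, the \emph{target} $\pi(a)$ is either a point of $A$ in the row of $\bar a$, or an endpoint of that row. In the second case, $t_{\pi(a)}$ denotes that endpoint. We call $a$ a \emph{loop} if $\pi(a)=a$, and \emph{inner} if $\pi(a)\in A\setminus\{a\}$.
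\end{definition}

Note that $a$ can be a loop only if $a$ and $\bar a$ are in the same row.

\begin{lemma}\label{L:reduce}
There are $2^m$ arrow systems $(A,\pi)$, listed with repetitions and signs, and depending only on the arrangement of the points and on the pairing, with the following property. For each point $a$, let $C_a$ and $G_a$ be continuous on $I_a\times I_{\bar a}$, with $C_a(s,t)=C_{\bar a}(t,s)$ and $\partial_2G_a=C_a$. Then
\begin{equation}\label{E:reduce}
 \int_\Delta\prod_{\text{pairs }\{a,\bar a\}}C_a(t_a,t_{\bar a})\,dt
 =\sum_{(A,\pi)}\pm\int_{\Delta(A)}\prod_{a\in A}G_a(t_a,t_{\pi(a)})\,dt .
\end{equation}
\end{lemma}

Given an arrow system and measurable functions $F_a$ on $I_a\times I_{\bar a}$, we set
\[
 \|F_a\|_*=\begin{cases}
 \|s\mapsto F_a(s,s)\|_{L^2(I_a)}&\text{if $a$ is a loop,}\\[2pt]
 \sup_{t\in I_{\bar a}}\|F_a(\cdot,t)\|_{L^2(I_a)}&\text{otherwise.}
 \end{cases}
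\]

\begin{lemma}\label{L:CS}
For every arrow system, the integral $J=\int_{\Delta(A)}\prod_{a\in A}|F_a(t_a,t_{\pi(a)})|\,dt$ satisfies
\begin{equation}\label{E:CS1}
 J\le\prod_{a\in A}|I_a|^{1/2}\|F_a\|_* .
\end{equation}
If all intervals have length at most one and $b$ is inner, then also
\begin{equation}\label{E:CS2}
 J\le\|F_b\|_{L^2(I_b\times I_{\bar b})}\prod_{a\in A\setminus\{b\}}\|F_a\|_* .
\end{equation}
\end{lemma}

\subsection{The proofs of Lemmas \ref{L:reduce} and \ref{L:CS}}

\begin{proof}[Proof of Lemma \ref{L:reduce}]
We process the pairs one at a time. After $k$ steps, the integral is a signed sum of $2^k$ terms, each of the following form.

One point has been deleted from each of $k$ \emph{processed} pairs. The domain is $\Delta(A')$, where $A'$ is the set of points still present. Each unprocessed pair contributes its original factor. The surviving point $a$ of a processed pair contributes $G_a(t_a,t_{\pi(a)})$, where $\pi(a)$ is an endpoint of the row of $\bar a$ or a point of $A'$ in that row. In addition,
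\begin{equation}\label{E:invariant}
 \text{at most one point belonging to an unprocessed pair is a target.}
\end{equation}
This is true for $k=0$.

Consider such a term with $k<m$. If a point of an unprocessed pair is a target, call it $a$. Otherwise let $a$ be any point of an unprocessed pair, chosen by some fixed rule. By \eqref{E:invariant}, $\bar a$ is not a target. Hence $t_{\bar a}$ occurs in no factor other than $C_a(t_a,t_{\bar a})$.

Let $c^-$ and $c^+$ be the neighbours of $\bar a$ among the points of $A'$ in its row, a missing neighbour being replaced by the endpoint of the row. The other variables range over $\Delta(A'\setminus\{\bar a\})$. When they are fixed, $t_{\bar a}$ ranges from $t_{c^-}$ to $t_{c^+}$, and
\[
 \int_{t_{c^-}}^{t_{c^+}}C_a(t_a,t)\,dt=G_a(t_a,t_{c^+})-G_a(t_a,t_{c^-}).
\]
This gives two terms, in which $\bar a$ is deleted and $\pi(a)=c^+$ or $\pi(a)=c^-$. No earlier target has been deleted. The pair of $a$ is now processed, so in each of the two terms only the new target can belong to an unprocessed pair. Thus \eqref{E:invariant} is preserved. After $m$ steps we arrive at \eqref{E:reduce}.
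\end{proof}

\begin{proof}[Proof of Lemma \ref{L:CS}]
Enlarge the domain to $\prod_{a\in A}I_a$. The cycles of the map $\pi$ are disjoint. We may thus split $A=A_1\cup A_2$ into disjoint sets so that each cycle of length at least two meets both. By the Cauchy--Schwarz inequality, $J\le(J_1J_2)^{1/2}$, where
\[
 J_i=\int\prod_{a\in A_i}F_a(t_a,t_{\pi(a)})^2\prod_{a\in A}dt_a .
\]
Every non-empty subset of $A_1$ contains a point that is not the target of another point of the subset, since otherwise the subset would contain a cycle of length at least two. We can therefore integrate the variables of $A_1$ in such an order that $t_a$, when its turn comes, occurs only in $F_a$. Each integration is bounded by $\|F_a\|_*^2$, uniformly in the other variables. Integrating the variables of $A_2$ last, we get
\[
 J_1\le\prod_{a\in A_1}\|F_a\|_*^2\prod_{a\in A_2}|I_a| .
\]
The symmetric bound holds for $J_2$, and \eqref{E:CS1} follows.

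If $b$ is inner, choose the splitting so that $b\in A_1$ and $\pi(b)\in A_2$. This is possible, because a cycle containing $b$ also contains $\pi(b)$, while on any other cycle at most one point has been assigned. In $J_1$, keep $\int F_b(t_b,t_{\pi(b)})^2dt_b$ as a function of $t_{\pi(b)}$ until the last stage. Its integral is $\|F_b\|^2_{L^2(I_b\times I_{\bar b})}$, which gives \eqref{E:CS2}.
\end{proof}

\section{Construction of the lift}

In this section $X=(X^1,\dots,X^n)$ is a continuous centred Gaussian process with independent components, which need not have the same law. Recall the definition \eqref{E:rho} of $\varrho$.

\begin{theorem}\label{T:lift}
Assume that each component of $X$ has a Sobolev variogram.
\begin{enumerate}[(a)]
\item For every $N$ and $\alpha<1/4$, the level-$N$ lifts $\X^\eps$ converge in the $\alpha$-H\"older rough path metric, in $L^m(\Omega)$ for all finite $m$. The limit $\X$ does not depend on the mollifier.
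\item The bound \eqref{E:moment} holds for all $0\le s\le t\le1$ and all words.
\item Let $0<\alpha<1$, $1/\alpha<p<\infty$ and $0<q<\infty$. If
\[
 \sum_{j\ge1}2^{j\alpha q}\Big(\int_0^{1-2^{-j}}\varrho(t,t+2^{-j})^p\,dt\Big)^{q/p}<\infty,
\]
then, at every level, $\X$ has finite $\mathbf B^\alpha_{p,q}$ norm almost surely.
\end{enumerate}
\end{theorem}

\begin{remark}
The right-hand side of \eqref{E:moment} is the $2m$-th moment of a centred Gaussian variable with standard deviation $\varrho(s,t)$. For Brownian motion $\varrho(s,t)^2=t-s$, and equality holds when all the words consist of the same single letter. When the hypothesis of \cite{FV1} is also satisfied, the two lifts agree, since both are limits of mollifications \cite[Chapter 15]{FV2}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{T:lift}]
Fix $s<t$ and words $w_1,\dots,w_\ell$ of total length $2m$. Let $X^\eps$ and $X^{\eps'}$ be two mollifications, and consider
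\begin{equation}\label{E:mixed}
 \EE\big[\X^{\eps_1,w_1}_{st}\cdots\X^{\eps_\ell,w_\ell}_{st}\big],\qquad\eps_1,\dots,\eps_\ell\in\{\eps,\eps'\}.
\end{equation}
To each factor we assign a row, with interval $[s,t]$ and one point for each letter of the word. By Wick's formula, \eqref{E:mixed} is a sum of integrals as on the left of \eqref{E:reduce}. The sum runs over those pairings that join equal letters, of which there are at most $(2m-1)!!$.

Apply Lemma \ref{L:reduce} with the kernels of Lemma \ref{L:mollify}. Then \eqref{E:mixed} becomes a signed sum of at most $2^m(2m-1)!!$ terms
\begin{equation}\label{E:term}
 \int_{\Delta(A)}\prod_{a\in A}G_a(t_a,t_{\pi(a)})\,dt .
\end{equation}
Each $G_a$ is one of $G^{\eps\eps}$, $G^{\eps\eps'}$, $G^{\eps'\eps}$, $G^{\eps'\eps'}$, for the component given by the letter of $a$. A loop lies within one row, and so involves only $G^{\eps\eps}$ or $G^{\eps'\eps'}$.

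{\it Step 1: uniform bounds.} By \eqref{E:mollbound}, $\|G_a\|_*\lesssim K$ for every $a$. By \eqref{E:CS1}, the moment \eqref{E:mixed} is then $O(|t-s|^{m/2})$, uniformly in $\eps$ and $\eps'$. In particular, for all $N$ and $k$,
\begin{equation}\label{E:uniform}
 \sup_\eps\EE\|\X^\eps_{st}\|_N^k\lesssim|t-s|^{k/4}.
\end{equation}

{\it Step 2: convergence of moments.} We claim that, as $\eps,\eps'\to0$, the term \eqref{E:term} converges to the same expression with each $G_a$ replaced by the kernel $G$ of the relevant component, and each loop factor replaced by zero.

First replace the kernels of the inner points by $G$, one at a time. By \eqref{E:CS2} and the strong convergence in Lemma \ref{L:mollify}, the error tends to zero. Next replace these kernels by $G\mathbf 1_{\{|G|\le L\}}$. By \eqref{E:CS2} again, the error tends to zero as $L\to\infty$, uniformly in $\eps$ and $\eps'$. The same is true for the proposed limit.

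It remains to treat a fixed $L$. The factor of a point $a$ that is not inner is a function of $t_a$ alone. By Lemma \ref{L:mollify}, it is bounded in $L^2$ and converges weakly, to zero if $a$ is a loop and to $G(\cdot,t_{\pi(a)})$ otherwise. These factors depend on distinct variables, so their product converges weakly in $L^2([s,t]^A)$. It is integrated against a fixed bounded function, namely the indicator of $\Delta(A)$ times the truncated kernels. The claim follows.

{\it Step 3: convergence of the lifts.} The limit in Step 2 does not depend on the choice of $\eps_1,\dots,\eps_\ell\in\{\eps,\eps'\}$. Taking $\ell=2$ and $w_1=w_2=w$, we obtain
\[
 \lim_{\eps,\eps'\to0}\EE\big|\X^{\eps,w}_{st}-\X^{\eps',w}_{st}\big|^2=0 .
\]
By \eqref{E:uniform} and (R1), the $\alpha'$-H\"older norms of $\X^\eps$ have uniformly bounded moments for $\alpha<\alpha'<1/4$. The pointwise Cauchy property thus implies the Cauchy property in probability for the uniform metric and, by interpolation, for the $\alpha$-H\"older metric. The moment bounds upgrade this to $L^m(\Omega)$ for all $m$. Since the two mollifiers were arbitrary, (a) is proved.

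{\it Step 4: bounds for the limit.} The moments of $\X$ are the limits found in Step 2. On $[s,t]$ we have $(t-s)^{1/2}\|G\|_*\le\frac12\varrho(s,t)^2$ for points that are not loops. By \eqref{E:CS1}, each of the at most $2^m(2m-1)!!$ terms is bounded by $(\frac12\varrho(s,t)^2)^m$. This proves (b).

It follows from (b) that $\EE\|\X_{st}\|_N^k\lesssim\varrho(s,t)^k$ for every $k$. Choose $k\ge\max\{p,q\}$. By the inequalities of Jensen and Minkowski,
\[
 \EE\Big(\int_0^{1-h}\|\X_{t,t+h}\|_N^p\,dt\Big)^{q/p}\lesssim\Big(\int_0^{1-h}\varrho(t,t+h)^p\,dt\Big)^{q/p}.
\]
Under the hypothesis of (c), the series in (R3) therefore has finite expectation.
\end{proof}

\section{The exact threshold}

From here on, $X$ has stationary increments and $n\ge2$ independent, identically distributed components. The objects $V$, $\nu$, $r$, $S$ and $\mathcal A$ refer to one component.

\subsection{One integral controls all the others}

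The derivative $\dot X^\eps$ is stationary, with spectral measure $|\hat\varphi(\eps\xi)|^2\nu(d\xi)$. We write $V_\eps$, $r_\eps$ and $\mathcal A_\eps$ for the corresponding quantities. By the independence of the components and Fatou's lemma,
\begin{equation}\label{E:Fatou}
 \EE\big|\X^{\eps,12}_{t,t+h}\big|^2=\mathcal A_\eps(h)\qquad\text{and}\qquad\liminf_{\eps\to0}\mathcal A_\eps(h)\ge\mathcal A(h).
\end{equation}

\begin{proposition}\label{P:area}
Assume that $V\in H^1_\loc$. For $0\le t<t+h\le1$, every word $w$ and every $m\ge1$,
\[
 \|\X^w_{t,t+h}\|_{L^m(\Omega)}\lesssim_{|w|,m}r(h)^{|w|}\qquad\text{and}\qquad
 \EE\big|\X^{12}_{t,t+h}\big|^2\asymp r(h)^4\asymp S(h).
\]
The constants do not depend on the covariance.
\end{proposition}

\begin{proof}
Since $V'$ is odd, $\varrho(t,t+h)^4\le8r(h)^4$. The first bound is then a consequence of Theorem \ref{T:lift}(b). By Lemma \ref{L:spectral}, \eqref{E:Fatou} and the first bound,
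\[
 r(h)^4\lesssim S(h)\lesssim\mathcal A(h)\le\EE\big|\X^{12}_{t,t+h}\big|^2\lesssim r(h)^4.\qedhere
\]
\end{proof}

Whatever the covariance of $X$, the proposition applies to $X^\eps$. Its variance function is smooth, and its canonical lift is the classical one.

\subsection{Differential equations}

Let $Y^\eps$ be the solution of \eqref{E:main} driven by $X^\eps$.

\begin{theorem}\label{T:equiv}
Fix $\alpha\in(1/5,1/4)$. The following are equivalent.
\begin{enumerate}[(a)]
\item $V\in H^1_\loc(\RR)$.
\item The spectral measure satisfies \eqref{E:criterion}.
\item For every mollifier, $\X^\eps$ converges in probability as an $\alpha$-H\"older rough path.
\item For some mollifier and some sequence $\eps\to0$, the variables $\X^{\eps,12}_{0,1}$ are tight.
\item For every mollifier, every $f\in C_b^\infty$ and every $y$, the solutions $Y^\eps$ converge in probability, uniformly on $[0,1]$.
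\item There are a mollifier, a sequence $\eps\to0$, and data $f\in C_b^\infty$ and $y$ with $[f_i,f_j](y)\neq0$ for some $i,j$, such that the laws of $Y^\eps$ are tight in the space of continuous paths.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{L:spectral} gives (b)$\Rightarrow$(a), Theorem \ref{T:lift} gives (a)$\Rightarrow$(c), and (R2) gives (c)$\Rightarrow$(e). The implications (c)$\Rightarrow$(d) and (e)$\Rightarrow$(f) are clear.

Suppose now that (b) fails. We show that (d) and (f) fail as well. By Lemma \ref{L:spectral}, \eqref{E:Fatou} and Proposition \ref{P:area},
\begin{equation}\label{E:blowup}
 \lim_{\eps\to0}r_\eps(h)=\infty\qquad\text{for every }h\in(0,1].
\end{equation}

{\it Step 1: divergence of the area.} The norms of $\X^{\eps,12}_{0,1}$ in $L^2(\Omega)$ and $L^4(\Omega)$ are both comparable to $r_\eps(1)^2$. By the Paley--Zygmund inequality, $\PP(|\X^{\eps,12}_{0,1}|\ge c\,r_\eps(1)^2)\ge c$ for an absolute constant $c>0$. This excludes (d).

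{\it Step 2: divergence of the solutions.} Let $f$ and $y$ be as in (f), and fix $\delta\in(0,1)$. The function $r_\eps$ is continuous and non-decreasing, and vanishes at zero. By \eqref{E:blowup}, there are $h_\eps\to0$ with $r_\eps(h_\eps)=\delta$.

For the process $t\mapsto\delta^{-1}X^\eps_{h_\eps t}$, the function $r$ satisfies $r(1)=1$, and hence $r(h)\le h^{1/4}$ for $h\le1$. Proposition \ref{P:area} and (R1) show that
\[
 \EE\|\X^\eps\|^m_{1/\alpha\text{-var};[0,h_\eps]}\lesssim_{m,n,\alpha}\delta^m\qquad\text{for all }m.
\]
In the expansion (R2) on $[0,h_\eps]$, the terms with $|w|\ge3$ and the remainder are therefore $O(\delta^3)$ in $L^2(\Omega)$. The increment $X^\eps_{0,h_\eps}$ tends to zero in $L^4(\Omega)$, because the variance of each component is at most $2\|\varphi\|_{L^1}^2V(h_\eps)$. We also have $\X^{\eps,ij}_{st}+\X^{\eps,ji}_{st}=X^{\eps,i}_{st}X^{\eps,j}_{st}$. It follows that
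\[
 Y^\eps_{h_\eps}-y=Q_\eps+E_\eps,\qquad Q_\eps=\sum_{i<j}[f_i,f_j](y)\,\X^{\eps,ij}_{0,h_\eps},\qquad
 \limsup_{\eps\to0}\|E_\eps\|_{L^2(\Omega)}\le C\delta^3 .
\]
The variables $\X^{\eps,ij}_{0,h_\eps}$ with $i<j$ are orthogonal, as one sees by changing the sign of a single component. By Proposition \ref{P:area}, the norms of $Q_\eps$ in $L^2(\Omega)$ and $L^4(\Omega)$ are both comparable to $\delta^2$. Hence $\PP(|Q_\eps|\ge2c\delta^2)\ge2c$, where $c>0$, like $C$, is independent of $\delta$ and $\eps$.

By Chebyshev's inequality, $\limsup_\eps\PP(|E_\eps|\ge c\delta^2)\le C^2c^{-2}\delta^2$. For sufficiently small $\delta$, we conclude that
\[
 \liminf_{\eps\to0}\PP\big(|Y^\eps_{h_\eps}-Y^\eps_0|\ge c\delta^2\big)\ge c .
\]
Since $h_\eps\to0$, no sequence of these laws is tight.
\end{proof}

\subsection{Besov regularity}

\begin{theorem}\label{T:Besov}
Assume that $V\in H^1_\loc$. Let $N\ge2$, $0<\alpha<1$, $1/\alpha<p<\infty$ and $0<q<\infty$. The level-$N$ lift has finite $\mathbf B^\alpha_{p,q}$ norm almost surely if and only if
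\begin{equation}\label{E:Besov}
 \int_0^1\Big(\frac{r(h)}{h^\alpha}\Big)^q\frac{dh}h<\infty .
\end{equation}
\end{theorem}

\begin{proof}
Put $a_j=(2^{j\alpha}r(2^{-j}))^q$. Since $r$ is non-decreasing, \eqref{E:Besov} is equivalent to $\sum_ja_j<\infty$. Sufficiency follows from Theorem \ref{T:lift}(c).

Suppose that $\sum_ja_j=\infty$. Then $r(h)>0$ for all $h$, and we may define
\[
 Z_j=\frac1{r(2^{-j})}\int_0^{1/2}\big|\X^{12}_{t,t+2^{-j}}\big|^{1/2}\,dt,\qquad j\ge1 .
\]
By Proposition \ref{P:area} and H\"older's inequality, $\EE Z_j\gtrsim1$ and $\EE Z_j^2\lesssim1$. Thus $\PP(Z_j\ge c)\ge c$ for some $c>0$. For each $J$, the ratio
\[
 \frac{\sum_{j\le J}a_j\mathbf 1_{\{Z_j\ge c\}}}{\sum_{j\le J}a_j}
\]
lies in $[0,1]$ and has mean at least $c$. It is therefore at least $c/2$ with probability at least $c/2$. Letting $J\to\infty$, we find that $\sum_ja_jZ_j^q=\infty$ with probability at least $c/2$. This sum is bounded by the series in (R3).
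\end{proof}

\begin{remark}\label{R:log}
Let $\nu(d\xi)=|\xi|^{1/2}\log^{-\kappa}(e+|\xi|)\,d\xi$, a logarithmic correction of fractional noise with $H=1/4$. The lift exists if and only if $\kappa>1/2$. In that case
\[
 r(h)^4\asymp S(h)\asymp h\log^{1-2\kappa}(1/h)\qquad\text{as }h\to0,
\]
so that $\X\in\mathbf B^{1/4}_{p,q}$ almost surely if and only if $q(2\kappa-1)>4$. The level-three theory of \cite{FS} at $\alpha=1/4$ requires $q\le4$, and thus applies exactly when $\kappa>1$. For $1/2<\kappa\le1$ we use the fourth level of the lift.
\end{remark}

\section{Integrability}\label{S:tail}

Assume that $V\in H^1_\loc$, and fix $\alpha\in(1/5,1/4)$. Following \cite{CLL}, let $\mathcal N$ be the least number of intervals in a partition of $[0,1]$ such that the homogeneous $1/\alpha$-variation of $\X$ on each of them is at most one.

For $h=2^{-j}$ and $i\in\ZZ$, let $c_i$ be the mean of $V'$ over $((i-1)h,(i+1)h)$, and set
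\[
 \omega_i^2=\int_{(i-1)h}^{(i+1)h}|V'-c_i|^2,\qquad\omega(h)^2=\sum_{|i|<1/h}\omega_i^2 .
\]
Since $V'$ is odd, $c_0=0$ and $\omega_{-i}=\omega_i$. Since $V'\in L^2(-1,1)$, we have $\omega(h)\to0$ as $h\to0$. For $M$ a power of two, put $\bar\omega(M)=M^{-1}+\sup_{h\le1/M}\omega(h)$.

\begin{theorem}\label{T:tail}
There are $c,C>0$, depending only on $n$ and $\alpha$, such that, for all sufficiently large powers of two $M$,
\[
 \PP(\mathcal N>CM)\le2\exp\big(-cM/\bar\omega(M)\big).
\]
In particular, $\EE e^{\lambda\mathcal N}<\infty$ for every $\lambda>0$.
\end{theorem}

The proof rests on the following estimate, which takes the place of independence of increments. The exponent $24$ is chosen so that $24/|w|$ is an even integer for $1\le|w|\le4$.

\begin{lemma}\label{L:many}
Let $I_1,\dots,I_\ell$ be distinct dyadic subintervals of $[0,1]$ of length $h$, and let $k\ge1$ be an integer. Then
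\[
 \EE\prod_{j=1}^\ell\|\X_{I_j}\|^{24k}\le(4n^4)^\ell\Big(48k\,(\ell h)^{1/2}\omega(h)\Big)^{12k\ell}.
\]
\end{lemma}

\begin{proof}
We have $V_\eps'\to V'$ in $L^2_\loc$, and the moments of $\X^\eps$ converge to those of $\X$. We may therefore assume that $X$ is smooth.

Bound the maximum over words by a sum. This leaves at most $(4n^4)^\ell$ expectations of the form
\[
 \EE\prod_{j=1}^\ell\big(\X^{w_j}_{I_j}\big)^{24k/|w_j|}.
\]
Expand one of them by Wick's formula. The rows with interval $I_j$ carry $24k$ points altogether, so there are $m=12k\ell$ pairs.

If $I_{\bar a}=I_a+ih$, apply Lemma \ref{L:reduce} with $G_a(s,t)=V'(t-s)-c_i$. This is allowed, since $\partial_2G_a(s,t)=V''(t-s)$ is the covariance of $\dot X^1$. The loop factors vanish, because $c_0=0$ and $V'(0)=0$. For the other points, $|I_a|^{1/2}\|G_a\|_*\le h^{1/2}\omega_i$. The weight $\theta(a,\bar a):=h^{1/2}\omega_i$ is symmetric in $a$ and $\bar a$. By \eqref{E:CS1}, the expectation is at most
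\[
 2^m\sum_{\text{pairings}}\ \prod_{\text{pairs}}\theta(a,\bar a).
\]
For a fixed point $a$, the Cauchy--Schwarz inequality gives $\sum_b\theta(a,b)\le24k(\ell h)^{1/2}\omega(h)$. Enumerate the pairings by repeatedly choosing a partner for the first unpaired point. The sum over pairings is then seen to be at most $(24k(\ell h)^{1/2}\omega(h))^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tail}]
{\it Step 1: reduction to dyadic intervals.} Call a dyadic interval $I$ \emph{good} if, for all $i\ge0$,
\[
 \|\X_J\|\le c_*2^{-\alpha i}\qquad\text{for every dyadic }J\subset I\text{ with }|J|=2^{-i}|I|,
\]
and \emph{bad} otherwise. Dyadic chaining gives $\|\X_{st}\|\lesssim c_*(|t-s|/|I|)^\alpha$ on a good interval. We fix $c_*=c_*(n,\alpha)$ so small that the $1/\alpha$-variation on a good interval is at most one.

Let $b$ be the number of bad intervals of length at most $1/M$. If $b$ is finite, the maximal good intervals of length at most $1/M$ partition $[0,1]$. Each of them has length $1/M$ or has a bad parent, so $\mathcal N\le M+2b$.

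For $j\ge0$, let $b_j$ be the number of dyadic intervals $J$ with $|J|=2^{-j}/M$ and $\|\X_J\|>c_*2^{-\alpha j}$. Every bad interval of length at most $1/M$ contains one of these, for some $j$. Each of them lies in $j+1$ dyadic intervals of length at most $1/M$. Hence
\begin{equation}\label{E:count}
 \mathcal N\le M+2\sum_{j\ge0}(j+1)b_j .
\end{equation}

{\it Step 2: the estimate at one scale.} Set
\[
 \kappa=\frac14-\alpha,\qquad\Lambda=\frac{c_*^2}{96e\,\bar\omega(M)},\qquad
 \ell_j=\lceil M2^{-\kappa j}\rceil,\qquad k_j=\lceil\Lambda2^{\kappa j}\rceil .
\]
Note that $\Lambda\to\infty$ as $M\to\infty$. We take $M$ so large that $\Lambda\ge1$.

With $h=2^{-j}/M$, we have $\ell_jh\le2^{-j}$. There are at most $(eM2^j/\ell_j)^{\ell_j}\le(e4^j)^{\ell_j}$ ways to choose $\ell_j$ dyadic intervals of length $h$. By Markov's inequality and Lemma \ref{L:many},
\[
 \PP(b_j\ge\ell_j)\le\big(4en^4\,4^j\big)^{\ell_j}\Big(48k_j\,c_*^{-2}\,2^{-j/2+2\alpha j}\,\bar\omega(M)\Big)^{12k_j\ell_j}.
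\]
Since $k_j\le2\Lambda2^{\kappa j}$ and $\frac12-2\alpha=2\kappa$, the expression in the last parentheses is at most $e^{-1}2^{-\kappa j}$. If $\Lambda$ is large enough, then $4en^4\,4^j\le(e2^{\kappa j})^{6k_j}$ for all $j$. Using $k_j\ell_j\ge\Lambda M$, we obtain
\[
 \PP(b_j\ge\ell_j)\le\big(e^{-1}2^{-\kappa j}\big)^{6\Lambda M}.
\]

{\it Step 3: conclusion.} For large $M$, these probabilities sum to at most $2e^{-6\Lambda M}$. If none of the events occurs, then $b_j\le M2^{-\kappa j}$ for all $j$, and \eqref{E:count} gives $\mathcal N\le CM$. This is the tail bound. The exponential moments are finite because $\bar\omega(M)\to0$.
\end{proof}

\begin{corollary}\label{C:Jacobian}
For $f\in C_b^\infty$, the suprema over $[0,1]$ of the norms of the Jacobian $\partial Y_t/\partial y$ and of its inverse have moments of all orders. The same holds for solutions of linear equations driven by $\X$. The expected signature of $\X$ has infinite radius of convergence, and it determines the law of the signature.
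\end{corollary}

\begin{proof}
By (R2) and the flow property, the quantities in the first two assertions are bounded by $C^{\mathcal N+1}$. By the factorial decay in Lyons' extension theorem \cite{L} and Chen's relation,
\[
 \sum_w\lambda^{|w|}|\X^w_{0,1}|\le C(\lambda)^{\mathcal N}\qquad\text{for every }\lambda>0.
\]
All these bounds have finite moments by Theorem \ref{T:tail}. Finally, an expected signature with infinite radius of convergence determines the law of the signature \cite[Section 6]{CL}.
\end{proof}

\begin{remark}\label{R:lacunary}
Let the components of $X$ be independent copies of
\[
 \sum_{j\ge1}2^{-j/2}j^{-1}\big(\xi_j\cos2^jt+\xi_j'\sin2^jt\big).
\]
Then $V'(u)=\sum_jj^{-2}\sin2^ju$ is bounded, and all the results above apply. The Cameron--Martin space contains $\sum_j2^{-j/2}j^{-2}\cos2^jt$. This function has infinite $q$-variation for every $q<2$, since a periodic function of finite $q$-variation has Fourier coefficients $O(|k|^{-1/q})$. The hypothesis of \cite{CLL} therefore fails. So does that of \cite{FV1}, because finite $\rho$-variation of the covariance forces Cameron--Martin paths to have finite $\rho$-variation \cite[Chapter 15]{FV2}.
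\end{remark}

\end{document}
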